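\documentclass{amsart}
\usepackage{amssymb}
\usepackage{a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sh}{\mathrm{Sh}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
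\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\per}{per}

\title{The period lattices of Darmon points over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the complex and $p$-adic tori that carry Darmon points with modular abelian varieties, over totally real fields and for arbitrary quaternion algebras and central characters. At real places we assume that the abelian variety comes from a Shimura curve, and we exclude one supercuspidal type. At finite places there is no restriction, and we also control the roots of unity in the periods at odd primes with non-solvable residual image.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real field and let $\Pi$ be the automorphic representation generated by a Hilbert newform over $F$ of parallel weight $2$. Write $\omega$ for its central character, $L$ for its Hecke field and $R$ for the ring of integers of $L$. We say that $\Pi$ \emph{comes from a Shimura curve} if $[F:\Q]$ is odd or $\Pi$ is square integrable at some finite place. In this case the Jacobian of a Shimura curve provides an abelian variety $A_\Pi/F$ of dimension $[L:\Q]$, which we choose to have an action of $R$.

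Guitart, Masdeu and Molina \cite{GMM} extended Darmon's construction of local points \cite{Dar} to arbitrary base fields and central characters. They start from a place $v$, which is real or has $\Pi_v$ Steinberg, and a quaternion algebra $B$ split at $v$ to which $\Pi$ transfers. They also choose a set of places $S$, and signs $\lambda$ at the set $\Sigma_B$ of archimedean places split in $B$. The cohomology of $B^\times$ then gives a lattice $Y$ and a torus
\[
\cT_v=\Hom(X,\C_v^\times)/Y,\qquad X=\Hom(R,\Z).
\]
Their points lie on $\cT_v$. To obtain points on $A_\Pi$ they assume the following statement, which for real $v$ is a form of Oda's period conjecture.

\begin{conjecture}[{\cite[Conjecture 3.8]{GMM}}]\label{conj}
The tori $\cT_v$ and $A_\Pi(\C_v)$ are $R$-equivariantly isogenous.
\end{conjecture}

For real $v$ this is known when $\Sigma_B=\{v\}$, see \cite[\S\S3, 5]{GMM}, and Oda \cite{Oda} proved it for certain base change forms. The period relations of Shimura and Yoshida \cite{Yos} hold up to algebraic factors, which is too coarse to determine an isogeny class. Guitart--Molina \cite{GM} derived partial evidence from Waldspurger's formula. For trivial $\omega$, Ichino--Prasanna \cite{IP} identified the Hodge structures attached to two algebras with the same $\Sigma_B$.

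For finite $v$ and trivial $\omega$ the conjecture is a theorem of Gehrmann--Rosso \cite{GR} and Spiess \cite{Spi}, after Darmon \cite{Dar} and Dasgupta \cite{Das} over $\Q$. These results compare logarithms and do not see the roots of unity of $F_v$. Over $\Q$ the roots of unity are the subject of the refined conjecture of Mazur--Tate \cite{MT}; see de Shalit \cite{dS} and, for Darmon's periods, Barrera Salazar--Llerena-C\'ordova \cite{BL}.

Our purpose is to prove Conjecture \ref{conj} for arbitrary $B$ and $\omega$. Twisting changes $\omega$ by a square, so the general case does not reduce to that of trivial central character. Call a finite place $w$ \emph{exceptional} if $\omega_w(-1)=-1$ and $\Pi_w\simeq\Pi_w\otimes\nu$ for every quadratic character $\nu$ of $F_w^\times$. Such a $\Pi_w$ is supercuspidal.

\begin{theorem}\label{thmA}
Let $v$ be real. Suppose that $\Pi$ comes from a Shimura curve and has no exceptional place. Then Conjecture \ref{conj} holds for all $B$, $S$ and $\lambda$.
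\end{theorem}

If $\Pi_v$ is Steinberg and $\fp$ is a prime of $L$, the Tate module $T_\fp A_\Pi$ is, over $F_v$, an extension of $R_\fp$ by $R_\fp(1)$. Let $q_\fp\in F_v^\times\hat\otimes R_\fp$ be its Kummer class. The \emph{periods} of an integral eigenclass, recalled in \S\ref{ss:nonarch}, belong to the same group, which we write additively.

\begin{theorem}\label{thmB}
Let $v$ be finite, with $\Pi_v$ the Steinberg representation.
\begin{enumerate}
\item Conjecture \ref{conj} holds for all $B$, $S$ and $\lambda$.
\item Let $\fp\nmid 2$ be such that $G_F$ acts on $A_\Pi[\fp]$ with non-solvable image. Then every period $I$ satisfies
\begin{equation}\label{eq:exact}
\ord_v(q_\fp)\cdot I=\ord_v(I)\cdot q_\fp\quad\text{in }F_v^\times\hat\otimes R_\fp .
\end{equation}
\end{enumerate}
\end{theorem}

Part (1) amounts to \eqref{eq:exact} modulo torsion. Part (2) adds the roots of unity, including those of order prime to $v$.

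Waldspurger's formula is quadratic in a toric period, whereas Theorem \ref{thmA} requires a relation in which no square root has to be taken. We therefore study the product of the periods along two different tori, an idea of Gross--Kohnen--Zagier \cite{GKZ}, in the form of a relative trace formula (compare \cite{HS}). Its geometric side involves only the coefficients of a two-dimensional Artin representation. We arrange for this representation to be dihedral in two ways. The second way leads to a quaternionic surface over a quadratic extension of $F$, and this surface does not depend on $B$. The proof of Theorem \ref{thmB} is a version with torsion coefficients of the argument of Greenberg--Stevens \cite{GS}, using deformations of principal series as in \cite{GR,Spi}.

Section \ref{s:periods} describes the periods in the form that we need. Sections \ref{s:arch} and \ref{s:nonarch} contain the archimedean and the non-archimedean proofs, and can be read independently. Section \ref{s:points} returns to Darmon points and lists what remains open.

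\section{Automorphic periods}\label{s:periods}

\subsection{Set up}
We view $\Qb$ inside $\C$. Reciprocity maps send uniformizers to arithmetic Frobenius elements. Let $\pi$ be the transfer of $\Pi$ to $G=B^\times$, and put $d=\#\Sigma_B$. Adding Steinberg primes to $S$ does not change the isogeny class of $\cT_v$, by the functorial isomorphism of \cite[Remark 2.4]{GMM}. We therefore take $S=\Sigma_B\cup\{v\}$. Level subgroups are always small enough that the arithmetic groups are torsion-free modulo the centre.

\subsection{Archimedean periods}\label{ss:arch}
Let $v\in\Sigma_B$ and
\[
\Sh_B=G(F)\backslash(\cH^\pm)^{\Sigma_B}\times G(\A_F^\infty)/U,\qquad \cH^\pm=\C\smallsetminus\R,
\]
where $U$ may shrink as needed. For $w\in\Sigma_B$ let $c_w$ be the involution $z_w\mapsto\bar z_w$. We call a differential form \emph{multilinear} if it has degree one in each variable $z_w$. On such forms we have the Hodge star $*_w$ in the variable $z_w$. The square integrable harmonic multilinear forms are those attached to cuspidal representations of parallel weight $2$.

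For a system of signs $\lambda$, let $H^\lambda$ be the subspace of the $\pi$-part of $\varinjlim_U H^d(\Sh_B,\Qb)$ on which $c_w=\lambda_w$ for all $w$. It is an irreducible representation of $G(\A_F^\infty)$. As in \cite{GMM}, take $\lambda_v=1$ and let $\lambda^-$ differ from $\lambda$ only at $v$. Fix an isomorphism $j\colon H^{\lambda^-}\to H^\lambda$.

An element $\sigma\in G_\Q$ acts on the coefficients and carries the $\pi$-part to the $\pi^\sigma$-part. The operator $*_v$ anticommutes with $c_v$, and commutes with the other $c_w$ and with $G(\A_F^\infty)$. Identifying classes with harmonic forms, we obtain $\Omega_\sigma\in\C^\times$ with
\begin{equation}\label{eq:Omega}
*_v\,\sigma(y)=\Omega_\sigma\,\sigma(jy)\qquad (y\in H^{\lambda^-}).
\end{equation}
Let $\Omega_v(\pi,\lambda)$ be the family $(\Omega_\sigma)_\sigma$, taken modulo the families $(\sigma(a))_\sigma$ with $a\in\Qb^\times$.

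\begin{lemma}\label{lem:Omega}
For fixed $\Pi$, the class $\Omega_v(\pi,\lambda)$ determines $\cT_v$ up to $R$-equivariant isogeny. This class is unchanged when $\pi$ is twisted by a totally even character $\eta$ of finite order.
\end{lemma}
\begin{proof}
Choose $j$ over $L$, so that $\Omega=(\Omega_\sigma)_\sigma$ lies in $(L\otimes\C)^\times$. By \cite[Proposition 3.5]{GMM}, $\cT_v$ is isogenous to $(L\otimes\C)/(R+\tau R)$, where $\tau$ is defined as follows. One takes a form $\phi$, holomorphic at $v$, for which $\phi+c_v\phi$ is a rational class of sign $\lambda$. Then $\phi-c_v\phi$ is $\tau$ times a rational class.

Since $*_v(\phi-c_v\phi)=-i(\phi+c_v\phi)$, we have $i\tau\Omega\in L^\times$. A family $(\sigma(a))_\sigma$ lies in $L\otimes\C$ only if $a\in L$, so $\Omega_v(\pi,\lambda)$ determines $\tau$ modulo $L^\times$. For the last assertion, multiplication by the locally constant function $\eta\circ\nrd$ is defined over $\Qb$ and commutes with $*_v$ and all $c_w$.
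\end{proof}

\subsection{Non-archimedean periods}\label{ss:nonarch}
Let $v$ lie above $p$, with $\Pi_v$ Steinberg, so that $\omega_v=1$. Let $\fp$ be any prime of $L$. Put $\cO=R_\fp$, $\bar G=\PGL_2(F_v)$ and $\Gamma=G(F)^+/F^\times$, where $+$ denotes totally positive norm. Fix a level $U^v$ away from $v$.

For an $\cO[\bar G]$-module $W$ and an $\cO$-module $N$, let $\cA(W,N)$ be the $\Gamma$-module of functions $G(\A_F^{v,\infty})/U^v\to\Hom_\cO(W,N)$ with central character $\omega$. We write
\[
H^i(W)=H^i(\Gamma,\cA(W,L_\fp/\cO)),
\]
and $H_i(W)$ for its Pontryagin dual, which is the corresponding homology group.

Let $\St$ be the Steinberg representation over $\cO$, and let $\phi\in H^d(\Gamma,\cA(\St,\cO))$ have the Hecke eigenvalues of $\pi$. A continuous homomorphism $\ell\colon F_v^\times\to\cO/\fp^n$ defines an extension
\[
0\to\St/\fp^n\to\cE(\ell)\to\cO\to0 .
\]
Here $\cE(\ell)$ consists of the pairs $(\varphi,y)$, with $y\in\cO$ and $\varphi\colon\GL_2(F_v)\to\cO/\fp^n$ locally constant and taken modulo constants, such that
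\[
\varphi\left(\left(\begin{smallmatrix}a_1&*\\0&a_2\end{smallmatrix}\right)g\right)=\varphi(g)+y\ell(a_2).
\]
Embed $\cO/\fp^n$ in $L_\fp/\cO$. The connection morphism sends $\phi\bmod\fp^n$ to an element of $H^{d+1}(\cO)$ of the form $\ell\circ\per_\phi$, for a homomorphism
\[
\per_\phi\colon H_{d+1}(\cO)\longrightarrow F_v^\times\hat\otimes\cO
\]
independent of $\ell$ and $n$. The \emph{periods} of $\phi$ are the values of $\per_\phi$.

Suppose that $\phi$ is non-torsion and has sign $\lambda$. By \cite[Propositions 3.1 and 3.5]{GMM}, some period has non-zero valuation, and modulo torsion all periods are proportional to the generator $q_\pi$ of $Y$.

\section{Archimedean uniformization}\label{s:arch}

In this section $v$ is real and $\Pi$ has no exceptional place. We assume $F\ne\Q$, since otherwise $\Sigma_B=\{v\}$.

\subsection{Auxiliary characters}
Choose a totally real quadratic extension $F'/F$, with character $\eta$, and let $\Pi'$ be the base change of $\Pi$, which is cuspidal. We impose two conditions at finite places $w$:
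\begin{itemize}
\item if $\omega_w(-1)=-1$, then $w$ does not split in $F'$;
\item if $\Pi_w$ is square integrable, then so is $\Pi'_u$ for $u\mid w$.
\end{itemize}
These are compatible. Indeed, let $\Pi_w$ be square integrable. If $\omega_w(-1)=1$, let $w$ split. Otherwise $\Pi_w$ is supercuspidal, and since $w$ is not exceptional we can take $\eta_w$ with $\Pi_w\not\simeq\Pi_w\otimes\eta_w$.

Let $v_1,v_2$ be the places of $F'$ above $v$. Let $B'/F'$ be the quaternion algebra ramified exactly at the other real places, and let $\pi'$ be the transfer of $\Pi'$ to $B'^\times$. None of this depends on $B$ or $\lambda$.

The character $\omega\circ N_{F'/F}$ is trivial on $-1$ at every place, so it is a square. Let $\mu$ be a Hecke character of $F'$ with $\mu^2=\omega^{-1}\circ N_{F'/F}$, and let $\mu^c$ be its conjugate over $F$. Then $\varrho=\Ind_{F'}^F\mu$ carries a symmetric form with multiplier $\omega^{-1}$, for which the lines $\mu$ and $\mu^c$ are orthogonal. The two isotropic lines are permuted through $\omega\det\varrho$, which restricts to $\mu^c/\mu$ over $F'$. If $\mu^c\neq\mu$, it follows that
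\[
\varrho=\Ind_K^F\chi,\qquad \chi|_{\A_F^\times}=\omega^{-1},
\]
where $K$ is the quadratic extension cut out by $\omega\det\varrho$. We call $(K,\chi)$ the pair attached to $\mu$. Its \emph{toric period} is the functional $f\mapsto\int_{K^\times\A_F^\times\backslash\A_K^\times}f\chi$.

\begin{lemma}\label{lem:mu}
There are two such characters $\mu_1,\mu_2$, with attached pairs $(K_i,\chi_i)$ and $K_1\ne K_2$, having the following properties.
\begin{enumerate}
\item We have $\mu_{1,u}(-1)=\lambda_w$ for $u\mid w\in\Sigma_B$. The signs of $\mu_1$ and $\mu_2$ agree at $v_1,v_2$ and differ at all other real places.
\item Each $K_i$ embeds in $B$, and the toric period of $(K_i,\chi_i)$ is non-zero on $\pi$.
\item Let $K'/F'$ be cut out by $\mu_1/\mu_2$. The toric period of $(K',\mu_1\circ N_{K'/F'})$ vanishes on every quaternionic transfer of $\Pi'$ other than $\pi'$.
\end{enumerate}
\end{lemma}
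\begin{proof}
The representation $\Pi'\otimes\mu$ has trivial central character. Put
\[
e_u(\mu)=\epsilon(\tfrac12,\Pi'_u\otimes\mu_u)\,\mu_u(-1).
\]
This is $1$ if $\Pi'_u$ is unramified, and $-\mu_u(-1)$ if $u$ is real. If $\Pi'_u$ is square integrable, it takes both signs as $\mu_u$ runs over its quadratic twists \cite{Wal91}.

By the theorem of Tunnell and Saito (see \cite[\S1.4]{YZZ}), the quaternion algebra over $F_w$ which supports a local toric functional for $(K,\chi)$ has invariant $\epsilon(\frac12,\Pi_w\times\varrho_w)\det\varrho_w(-1)$. By inductivity of $\epsilon$-factors this equals $\prod_{u\mid w}e_u(\mu)$. It is $1$ unless $\Pi_w$ is square integrable.

By the choice of $F'$, we can thus prescribe $\mu_1$ at the real places and above the ramified places of $\Pi$, in accordance with (1), so that these invariants are those of $B$. Prescribe $\mu_2$ in the same way at those finite places, and by (1) at the real ones. This gives the same invariants. Conditions at two further split primes make $\mu_1^c/\mu_1$ and $\mu_2^c/\mu_2$ non-trivial and distinct.

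The global root numbers $\prod_ue_u(\mu_i)$ equal the product of the invariants of $B$, which is $1$. By \cite[Theorem B]{FH}, the local conditions can therefore be met with
\[
L(\tfrac12,\Pi_{K_i}\otimes\chi_i)=L(\tfrac12,\Pi'\otimes\mu_i)\ne0 .
\]
Waldspurger's theorem \cite{Wal85} gives (2). In (3) the Tunnell--Saito invariant at $u$ is $e_u(\mu_1)e_u(\mu_2)$, which is the invariant of $B'$.
\end{proof}

\subsection{An Artin representation with two dihedral structures}
The fields $K_1$ and $K_2$ split at the same real places, namely those of $\Sigma_B$. Hence the third quadratic subextension $F^\sharp$ of $K_1K_2/F$ is totally real.

\begin{lemma}
There is an irreducible two-dimensional Artin representation $\theta$ of $F^\sharp$ whose tensor induction $\theta\otimes\theta^c$, with its natural symmetric form, is the orthogonal sum $\varrho_1\perp\varrho_2$.
\end{lemma}
\begin{proof}
The group $\mathrm{GO}_4$ is the quotient of $(\GL_2\times\GL_2)\rtimes\Z/2$ by the scalars $(a,a^{-1})$. The composite of $\varrho_1\perp\varrho_2$ with the projection to $\Z/2$ is the character $\eta^\sharp$ of $F^\sharp/F$. So the obstruction to lifting lies in the second term of the exact sequence
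\[
H^2(F^\sharp,\Qb^\times)\to H^2(F,\Qb^\times(\eta^\sharp))\to H^3(F,\Qb^\times)\to H^3(F^\sharp,\Qb^\times),
\]
where $\Qb^\times$ has trivial action. The first term vanishes by Tate's theorem. The last map is injective, because $H^3$ is detected at the real places and these split in $F^\sharp$. Thus a lift exists. If $\theta$ were reducible, $\varrho_1\oplus\varrho_2$ would contain a character.
\end{proof}

Consider a decomposition of $\varrho_1\perp\varrho_2$ into two orthogonal planes permuted by $G_F$. Their four isotropic lines have the form $x_a\otimes y_b$ with $a,b\in\{1,2\}$, and $G_{F^\sharp}$ permutes the lines $x_1,x_2$. Hence
\[
\theta=\Ind_M^{F^\sharp}\psi
\]
for a quadratic field extension $M/F^\sharp$ and a character $\psi$ of finite order. The $G_F$-sets of the two planes and of the four lines define \'etale $F$-algebras $E\subset\cK$. Each line singles out two embeddings of $M$, and this gives a reflex norm $\mathsf N\colon\cK^\times\to M^\times$. The Galois action on the lines is given by $\psi\circ\mathsf N$.

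We have two such decompositions:
\[
\begin{array}{c|c|c|c|c}
&\text{planes}&E&\cK&\psi\circ\mathsf N\\\hline
\mathrm{I}&\varrho_1,\ \varrho_2&F\times F&K_1\times K_2&(\chi_1,\chi_2)\\
\mathrm{II}&\mu_1\oplus\mu_2,\ \mu_1^c\oplus\mu_2^c&F'&K'&\mu_1\circ N_{K'/F'}
\end{array}
\]
In case I we have $M=K_1K_2$. When the cases are to be distinguished, we write $(M',\psi')$ in case II. By Lemma \ref{lem:mu}(1), $M'$ is totally complex above the real places $w\ne v$. Complex conjugations above $v$ act on $\theta$ by scalars. So $M$ and $M'$ are split above $v$, and every $F^\sharp_v$-isomorphism $M_v\simeq M'_v$ carries $\psi_v$ to $\psi'_v$. In both cases the restriction of $\psi$ to $\A_F^\times$ is $\omega^{-1}$ or $\omega^{-1}\eta$, hence totally even.

\subsection{Orbital integrals}
We treat both cases together. Write $N=N_{M/F^\sharp}$. For $\alpha\in F^{\sharp\times}$ let $V$ be the $F$-vector space $M$ with the quadratic form $Q(x)=\tr_{F^\sharp/F}(\alpha Nx)$, and let $T$ be the torus $\{t\in M^\times:Nt\in F^\times\}$.

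We use the standard description of quaternary forms \cite[\S15]{KMRT}. The even Clifford algebra $D$ of $V$ is a quaternion algebra over $E$ containing $\cK$. The group $D^\times$ acts on $V$ by similitudes, with $\cK^\times$ acting through $\mathsf N$. This identifies $D^\times/E^\times$ with $\mathrm{PGSO}(V)$ and $\cK^\times/E^\times$ with $T/F^\times$. Where $E$ splits, $V_w$ is similar to a quaternion algebra with its norm form, $D_w$ is the product of two copies of that algebra, and the action is $x\mapsto g_1x\bar g_2$.

At a real place, $V_w$ is thus either definite or $M_2(\R)$. A place of the second kind contributes a factor $\cH^\pm\times\cH^\pm$ to $\Sh_D$, in which an anisotropic vector $x$ defines the graph $z_1=xz_2$. For anisotropic $x\in V$, let $\delta_x$ be the current of integration over the product of these graphs.

A \emph{test function} is a locally constant $\Qb$-valued function $\Phi$ on $\{x\in V\otimes\A_F^\infty: Q(x)\text{ invertible}\}$, compactly supported modulo scalars, with $\Phi(ax)=\psi(a)\Phi(x)$ for scalars $a$. It defines a locally finite cycle with coefficients in $\Qb$ on $\Sh_D$:
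\[
\cZ(\Phi)(g)=\sum_{x\in V/F^\times,\ Q(x)\ne0}\Phi(g^{-1}x)\,\delta_x\qquad(g\in (D\otimes\A_F^\infty)^\times).
\]
Let $C$ be the toric cycle of $(\cK,\psi\circ\mathsf N)$. Integration over $C$ is integration against $\psi$ over the compact group $T(F)\A_F^\times\backslash T(\A_F)$, with the following conventions. At indefinite real places we identify $T(F_w)/F_w^\times$ with its orbit $i\R^\times\times i\R^\times$, invariantly oriented, and integrate forms. At the other places the maximal compact subgroup has volume one. Thus $C$ has coefficients in $\Qb$, and its signs under the involutions $c_u$ are those of $\psi\circ\mathsf N$.

Fix a function $h$ such that $h(s^2)$ is the Fourier transform of an even, smooth, compactly supported probability density. Then $h(0)=1$ and $|h|<1$ on $(0,\infty)$. If $\Delta$ is the Hodge Laplacian of $\cH^\pm$, then $h(\Delta)$ is an invariant smoothing operator with finite propagation. Let $\mathsf H$ be the product of these operators over all factors. As $m\to\infty$, the operator $\mathsf H^m$ converges strongly on square integrable forms to the harmonic projection. For $m\ge1$ put
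\[
J_m(\Phi)=\int_C *_{v_1}\mathsf H^m\cZ(\Phi).
\]
Here $*_{v_1}$ acts in the first variable above $v$, and only the multilinear part of the integrand contributes.

Suppose that $M/F$ and $\psi$ are unramified at a finite place $w$, and that $\alpha N(x_w)\in F_w^\times$ for some $x_w\in M_w^\times$. We take $x_w$ to be a unit for almost all $w$. Let $\Phi_w^{(n)}$ be the local test function which equals $\psi(x_w)$ on
\[
\{x\in x_w\cO_{M,w}:\ \ord_w(Q(x)/\alpha N(x_w))=n\}
\]
and vanishes off the scalar multiples of this set. Let $P$ be a finite set of finite places outside which these hypotheses hold. For an ideal $\fn$ prime to $P$ and a test function $\Phi_P$ at $P$, put $\Phi_\fn=\Phi_P\prod_{w\notin P}\Phi_w^{(\ord_w\fn)}$.

An anisotropic vector $x$ with $Nx$ invertible will be called \emph{regular}. Its invariant is $\xi=\alpha N(x)/Q(x)$, an invertible element of trace $1$. For $x\in V_P$ of invariant $\xi$ put
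\[
O_P(\xi)=\psi_P(x)^{-1}\int_{T(F_P)/F_P^\times}\psi_P(t)\Phi_P(t^{-1}x)\,dt,
\]
and put $O_P(\xi)=0$ if there is no such $x$. The map $x\mapsto\xi$ is a principal $T(F_P)$-bundle over the set of elements of trace $1$ in $\alpha F_P^\times N(M_P^\times)$. Therefore the test functions with regular support give exactly the locally constant, compactly supported functions $O_P$ on that set.

\begin{proposition}\label{prop:geom}
Let $r(\mathfrak b)$ be the coefficient, in the Dirichlet series $L(s,\theta^\vee)$, of the prime-to-$P$ part of the fractional ideal $\mathfrak b$. Then
\begin{equation}\label{eq:geom}
J_m(\Phi_\fn)=c\sum_\xi O_{v,m}(\xi)\,O_P(\xi)\,r(\xi\fn).
\end{equation}
The sum is finite and runs over the $\xi\in F^\sharp$ of trace $1$ which are positive at the real places not above $v$. The constant $c$ is a rational integer depending only on the archimedean data, and $c=1$ in case $\mathrm{II}$. Up to a constant sign, $O_{v,m}$ is the same function in both cases and for all $\alpha$.
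\end{proposition}
\begin{proof}
Only finitely many $T(F)$-orbits of vectors contribute, since $C$ is compact and $\mathsf H$ has finite propagation. As $M$ is a field, $T(F)$ acts freely on the anisotropic vectors, and the orbits are classified by $\xi$.

An element $\xi$ of trace $1$ is an invariant if and only if the quadratic form $x\mapsto\alpha N(x)/\xi$, with values in the line $F^\sharp/F$, has a non-trivial zero. By the Hasse--Minkowski theorem this holds as soon as $\xi$ is an invariant everywhere locally. Unfolding and inserting $1=\prod_w\psi_w(x)^{-1}$, we find $J_m=\sum_\xi\prod_wO_w(\xi)$. Here $O_w$ is defined like $O_P$. At an indefinite real place the test function is replaced by the form $\mathsf H^m\delta_x$, or by $*_{v_1}\mathsf H^m\delta_x$ if $w=v$.

Let $w\notin P$ be finite. Substituting $t^{-1}x=x_wy$ shows that $O_w(\xi)=\sum\psi(\mathfrak a)^{-1}$, the sum being over the integral ideals $\mathfrak a=(y)$ of $M_w$ of norm $\xi\fn$. This is the factor of $r(\xi\fn)$ at $w$. Both sides vanish if $\xi$ is not an invariant at $w$.

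At a definite place, $O_w$ is the characteristic function of the $\xi$ positive above $w$. At an indefinite place $w\ne v$, it is a signed sum of integrals $\int_{\gamma_1}h(\Delta)^{2m}\delta_{\gamma_2}$, where $\gamma_1,\gamma_2$ are components of $i\R^\times$ and $x(i\R^\times)$. These geodesics have distinct endpoints. Moreover,
\[
h(\Delta)^{2m}\delta_{\gamma_2}-\delta_{\gamma_2}=du,\qquad u=d^*\,\frac{h(\Delta)^{2m}-1}{\Delta}\,\delta_{\gamma_2},
\]
and $u$ is supported within bounded distance of $\gamma_2$. So each integral is an intersection number. For $x=(x_{ij})$ we have $\xi=(x_{11}x_{22},-x_{12}x_{21})/\det x$, and the geodesics cross exactly when both entries are positive. Hence $O_w$ is a constant integer on the interval of positive $\xi$, and is zero elsewhere. There is no such place in case II.

Finally, choose the isomorphism $M_v\simeq M'_v$ so that the first variables correspond. All elements of $F_v^{\sharp\times}$ are norms, so after multiplication by an element of $M_v^\times$ it becomes an isometry preserving $\xi$. This changes $O_{v,m}$ by a value of $\psi_v$ and by the sign of an orientation.
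\end{proof}

\subsection{Comparison of periods}

\begin{proposition}\label{prop:compare}
For all $B$ and $\lambda$ we have $\Omega_v(\pi,\lambda)=\Omega_{v_1}(\pi',(+,+))$.
\end{proposition}
\begin{proof}
Throughout, $\fn$ runs over the products of primes outside $P$ that split in $F'$. At such a prime, $\Phi_w^{(n)}$ is obtained from $\Phi_w^{(0)}$ by the usual Hecke operator, acting through either factor of $D_w^\times=\GL_2(F_w)^2$.

\emph{Case $\mathrm I$.} Let $K_1K_2$ act on $B$ by $x\mapsto k_1x\bar k_2$. Then $(B,\nrd)$ is one of the spaces $V$, with $D=B\times B$ and $C=C_1\times C_2$. The cycle $\cZ(\Phi)$ is a Hecke correspondence twisted by $\omega\circ\nrd$. It carries $C_2$ to a compact cycle $C_2(\Phi)$, and
\[
J_m(\Phi)=\pm\int_{C_1}*_v\mathsf H^{2m}\delta_{C_2(\Phi)} .
\]
One application of $\mathsf H$ turns each of the two cycles into a smooth multilinear form of compact support. So we may let $m\to\infty$, even if $\Sh_B$ is not compact, and we obtain
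\begin{equation}\label{eq:specI}
\lim_m J_m(\Phi_\fn)=\sum_{\pi_1}a_\fn(\pi_1)\,\mathcal J_{\pi_1}(\Phi_P).
\end{equation}
The sum is over finitely many cuspidal $\pi_1$ with Hecke eigenvalues $a_\fn(\pi_1)$. Up to sign, $\mathcal J_{\pi_1}(\Phi_P)=\int_{C_1}*_vy$, where $y$ is the $\pi_1$-component of the cohomology class of $C_2(\Phi_{(1)})$.

By Lemma \ref{lem:mu}(1), $C_1$ has sign $\lambda$ and $C_2$ has sign $-\lambda^-$. Each $c_w$ reverses orientation, so $y$ has sign $\lambda^-$. The $\pi_1$ with $a_\fn(\pi_1)=a_\fn(\pi)$ for all $\fn$ are $\pi$ and $\pi\otimes\eta$, because their base changes agree with $\Pi'$ at a set of primes of density one \cite{Ram}.

We claim that $\Phi_P$ can be chosen with regular support and
\begin{equation}\label{eq:nonzero}
\mathcal J_\pi(\Phi_P)+\mathcal J_{\pi\otimes\eta}(\Phi_P)\ne0 .
\end{equation}
The cycles $C_i$ define non-zero functionals $\beta_i$ on the finite part of $\pi$. This follows from Lemma \ref{lem:mu}(2), as the Mellin transform of the holomorphic Whittaker function does not vanish. Enlarge $P$ so that the $\beta_i$ are non-zero on vectors spherical outside $P$, that $\Phi_w^{(0)}$ is the unit of the Hecke algebra for $w\notin P$, and that $\pi_P\not\simeq(\pi\otimes\eta)_P$. Then $\mathcal J_\pi$ is, up to a non-zero factor, the generalized matrix coefficient of $\pi_P$ attached to $\beta_1$ and $\beta_2$. So $\mathcal J_\pi+\mathcal J_{\pi\otimes\eta}$ is a non-zero distribution on $B_P^\times$.

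Both summands are locally integrable functions. Indeed, a local toric functional is a multiple of an integral of matrix coefficients over the torus \cite{Wal85}. The local components are tempered \cite{Bla}, so matrix coefficients are bounded by a multiple of Harish-Chandra's function $\Xi$. This function is integrable on a torus modulo the centre, and $\int\Xi(t_1kt_2)\,dk=\Xi(t_1)\Xi(t_2)$ over a maximal compact subgroup. Fubini's theorem gives local integrability. The non-regular vectors form a closed set of measure zero, and the claim follows.

\emph{Case $\mathrm{II}$.} We may assume that $M'$ and $\psi'$ are also unramified outside $P$. Consider the $\xi$ in \eqref{eq:geom} with $r(\xi\fn)\neq0$ for some $\fn$. They belong to $F_w^\times N(M_w'^\times)$ for all finite $w\notin P$. Choose among them representatives $\alpha_1,\dots,\alpha_k$ for their classes in the finite group $F_P^{\sharp\times}/F_P^\times N(M_P'^\times)$.

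Each $\alpha_j$ gives a space $V_j$ of case II. Choose a test function $\Phi'_{j,P}$ on it whose orbital integral is the restriction of $\pm c\,O_P$ to the class of $\alpha_j$, the sign being that of Proposition \ref{prop:geom}. Since $r$ depends only on $\theta$, that proposition gives
\begin{equation}\label{eq:match}
J_m(\Phi_\fn)=\sum_jJ_m(\Phi'_{j,\fn})\qquad\text{for all $m$ and $\fn$}.
\end{equation}
The only real places at which $D_j$ splits are $v_1$ and $v_2$, so $\Sh_{D_j}$ is a compact surface. The limit of $J_m(\Phi'_{j,\fn})$ is a finite sum of terms $a_\fn(\pi_2)\int_C*_{v_1}y'$. Here $\pi_2$ is cuspidal on $D_j^\times$, and $y'$ is the component of the class of $\cZ(\Phi'_{j,(1)})$ belonging to $\pi_2$ and to the sign $(-,+)$.

If $y'\ne0$, then $\pi_2$ has the same eigenvalue at the two places above each prime that can divide $\fn$; this defines $a_\fn(\pi_2)$. If these eigenvalues are those of $\pi$, then $\pi_2$ is a transfer of $\Pi'$, again by \cite{Ram}. By Lemma \ref{lem:mu}(3), its term vanishes unless $D_j\simeq B'$ and $\pi_2\simeq\pi'$.

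\emph{Conclusion.} Distinct systems of Hecke eigenvalues are linearly independent. Thus \eqref{eq:specI} and \eqref{eq:match} show that the left side of \eqref{eq:nonzero} is the sum of the terms attached to $\pi'$.

Now apply $\sigma\in G_\Q$ to the values of $\psi$, $\psi'$ and of all the test functions. The orbital integrals at finite places are finite sums with rational weights, and the archimedean data do not change. So \eqref{eq:match} persists, while the cycles and their classes are conjugated by $\sigma$. By \eqref{eq:Omega} and the second part of Lemma \ref{lem:Omega}, the resulting identities read
\[
\Omega_\sigma(\pi)\,\sigma(a)=\Omega_\sigma(\pi')\,\sigma(a')\qquad(\sigma\in G_\Q),
\]
with $a,a'\in\Qb$ independent of $\sigma$. Finally $a\ne0$ by \eqref{eq:nonzero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Proposition \ref{prop:compare} and Lemma \ref{lem:Omega}, the isogeny class of $\cT_v$ is independent of $B$ and $\lambda$. As $\Pi$ comes from a Shimura curve, we may take $\Sigma_B=\{v\}$. In that case the conjecture holds by \cite[\S\S3, 5.1]{GMM}.
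\end{proof}

\section{Non-archimedean uniformization}\label{s:nonarch}

We use the notation of \S\ref{ss:nonarch}. We assume either that $\fp$ is as in Theorem \ref{thmB}(2), which we call the \emph{non-solvable case}, or that $\fp\mid p$. Fix a uniformizer $\varpi$ of $F_v$.

\subsection{Principal series}
Let $J\subset\bar G$ be the image of the matrices in $\GL_2(\cO_{F_v})$ that are upper triangular modulo $v^m$. The ratio $a_2/a_1$ of the diagonal entries maps $J$ onto $\Delta_m=(\cO_{F_v}/v^m)^\times$. Let $J^1$ be the kernel, and let $\mathsf U$ be the Hecke operator of $\left(\begin{smallmatrix}1&0\\0&\varpi\end{smallmatrix}\right)$.

Let $\delta$ be an $\cO$-module with an action $x\mapsto[x]$ of $F_v^\times/(1+v^m)$. Let $\mathcal I(\delta)$ be its unnormalized smooth induction to $\bar G$ from the upper triangular group, which acts through $a_2/a_1$. For $y\in\delta$, take the function in $\mathcal I(\delta)$ which is $J^1$-invariant, is supported on the cosets meeting $J$, and has value $y$ at $1$. This defines a map $\cInd_J^{\bar G}\delta\to\mathcal I(\delta)$. The next lemma is the smooth case of the resolutions used in \cite{GR}.

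\begin{lemma}\label{lem:res}
The following sequence is exact:
\[
0\to\cInd_J^{\bar G}\delta\xrightarrow{\ \mathsf U-[\varpi]\ }\cInd_J^{\bar G}\delta\to\mathcal I(\delta)\to0 .
\]
\end{lemma}
\begin{proof}
Elements of the compact induction are finite weighted sums of oriented paths of length $m$ in the tree of $\bar G$. A weighted path maps to a function supported on the ball of ends to which it points, and these functions generate $\mathcal I(\delta)$. The operator $\mathsf U'=[\varpi]^{-1}\mathsf U$ moves a path one step forward in all possible ways. This subdivides the ball and leaves the function unchanged.

A high power of $\mathsf U'$ moves any finite set of paths off itself, so $\mathsf U'-1$ is injective. Modulo its image, every element is supported on paths which point away from a fixed vertex and end at a fixed distance from it. Their balls are disjoint, so such an element maps to zero only if it is zero.
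\end{proof}

Put $\cD=H^d(\cInd_{J^1}^{\bar G}\cO)$. This is the cohomology of the quotient of the Shimura variety of level $U^vJ^1$ by the centre, with coefficients in $L_\fp/\cO$ twisted by $\omega$. The group $F_v^\times$ acts through $\Delta_m$ and $[\varpi]=\mathsf U$ on the part of $\cD$ where $\mathsf U$ is invertible. From now on we localize all cohomology at the maximal ideal attached to $\pi$ and $\fp$, at which $F_v^\times$ acts trivially. Let $C_m$ be the corresponding perfect complex of $\cO[\Delta_m]$-modules, with coefficients in $\cO$, so that $\cD=H^d(C_m\otimes L_\fp/\cO)$.

\begin{lemma}\label{lem:t}
There is a Hecke operator $t$, whose eigenvalue $t(\pi)$ is non-zero and independent of $m$, with the following properties. It acts on $C_m$ through a projective $\cO[\Delta_m]$-module in degree $d$, and $tH^d(C_m)\otimes L_\fp$ is cuspidal. In the non-solvable case we can take $t=1$.
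\end{lemma}
\begin{proof}
In the non-solvable case we use the theorem of Caraiani--Tamiozzo \cite[\S7]{CT}: the localized mod $\fp$ cohomology of a Hilbert or quaternionic Shimura variety, with or without compact supports, is concentrated in the middle degree. The same holds for the quotient by the centre, by the Hochschild--Serre spectral sequence in degrees below $d$ and by Poincar\'e duality above $d$. Nakayama's lemma shows that $C_m$ is a projective module in degree $d$. It is cuspidal because the maximal ideal is not Eisenstein.

Suppose that $\fp\mid p$. By Hida's control theorem, in the form for complexes (compare \cite[\S6]{KT}), the ordinary complexes $C_m$ are the derived base changes of one perfect complex $C_\infty$ over $\Lambda=\cO[[\cO_{F_v}^\times]]$. In characteristic zero $\pi$ occurs only in degree $d$. So over the completion of $\Lambda$ at the augmentation prime, the $\pi$-part of $C_\infty$ is a free module in degree $d$.

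The elements of the Hecke algebra of $C_\infty$ which factor through a finite free module in degree $d$ form an ideal, whose formation commutes with flat base change. This ideal therefore contains an element $t$ with $t(\pi)\ne0$. Since $\pi$ does not occur in the boundary cohomology, the same argument allows us to assume that $t$ kills the boundary complex. One-dimensional representations are not ordinary, and the lemma follows.
\end{proof}

Let $\cD_0\subset\cD$ be the image of the cuspidal part of $H^d(C_m)\otimes L_\fp$. The following statements hold up to groups killed by a power of $t$ which depends only on $d$.
\begin{enumerate}
\item[(a)] $\cD_0=\cD$ and $H^1(\Delta_m,\cD)=0$.
\item[(b)] $\cD^{\Delta_m}=\cD^{F_v^\times}+(\mathsf U-1)\cD^{\Delta_m}$.
\item[(c)] The natural map $H^d(\mathcal I(\delta))\to\Hom_{F_v^\times}(\delta,\cD)$ is bijective.
\end{enumerate}
Indeed, $t$ acts on $\cD$ through $\mathcal P\otimes L_\fp/\cO$ with $\mathcal P$ projective. This gives (a), and shows that the $\Delta_m$-invariants lift to invariant cuspidal classes in characteristic zero. On those classes the eigenvalue $1$ of $\mathsf U$ comes only from Steinberg representations, so it is semisimple. This gives (b). Finally, $t$ kills the cohomology of level $J^1$ below degree $d$, so (c) follows from Lemma \ref{lem:res} and the Hochschild--Serre spectral sequence.

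\subsection{The Galois relation}
Let $\mathbb T$ be the algebra generated by the Hecke operators at good primes and by $F_v^\times$ on the cuspidal part of $H^d(C_m)\otimes L_\fp$. It acts on $\cD_0$. The traces of the Galois representations of Hilbert eigenforms define a continuous function $\Theta\colon G_F\to\mathbb T$. Let $\varepsilon$ be the cyclotomic character, and view $[\,\cdot\,]$ as a character of $G_{F_v}$.

\begin{lemma}
For $g\in G_F$ and $s,s'\in G_{F_v}$ we have, in $\mathbb T$,
\begin{equation}\label{eq:CH}
\Theta(gss')-\varepsilon(s)[s]^{-1}\Theta(gs')-[s']\Theta(gs)+\varepsilon(s)[s]^{-1}[s']\Theta(g)=0 .
\end{equation}
\end{lemma}
\begin{proof}
Let $\pi_1$ be a cuspidal representation that contributes, with Galois representation $\rho$. It suffices to show that
\[
(\rho(s)-\varepsilon(s)[s]^{-1})(\rho(s')-[s'])=0
\]
on the tensor product of $\rho$ with the $\pi_1$-part.

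An eigencharacter $\delta$ of $F_v^\times$ on this part takes unit values, and $\pi_{1,v}$ is a quotient of $\mathcal I(\delta)$. By local-global compatibility \cite{Car,Tay,Ski}, $\rho|_{G_{F_v}}$ is an extension of $\delta$ by $\varepsilon\delta^{-1}$. This proves the relation when $\mathsf U$ acts semisimply.

Otherwise the Jacquet module of $\pi_{1,v}$ is a non-split self-extension of a character. Then $\fp\nmid p$, $\delta=\varepsilon\delta^{-1}$, and inertia acts by scalars. So $\rho(s)=\delta(s)(1+\ord_v(s)N_1)$ and $[s]=\delta(s)(1+\ord_v(s)N_2)$, with commuting operators $N_1,N_2$ of square zero. The relation follows from $(N_1+N_2)(N_1-N_2)=0$.
\end{proof}

Choose a basis of $T_\fp A_\Pi$ in which $G_{F_v}$ acts by $\left(\begin{smallmatrix}\varepsilon&*\\0&1\end{smallmatrix}\right)$. By irreducibility there is $g\in G_F$ whose lower left entry $g_{21}$ is non-zero. In the non-solvable case we take $g_{21}$ to be a unit.

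Let $\mathbb T_0$ be the largest quotient of $\mathbb T$ in which $F_v^\times$ becomes trivial. By \eqref{eq:CH}, the function
\[
\mathbf q(s)=\Theta(gs)-\Theta(g)
\]
is a cocycle with values in $\mathbb T_0(1)$. Its class lies in $H^1(F_v,\mathbb T_0(1))=F_v^\times\hat\otimes\mathbb T_0$, and specializes at $\pi$ to $g_{21}q_\fp$.

\subsection{Comparison of periods}

\begin{proposition}\label{prop:per}
There is an integer $e$, depending only on $d$, such that for every period $I$ of $\phi$
\[
4\,g_{21}\,t(\pi)^e\,\bigl(\ord_v(q_\fp)\cdot I-\ord_v(I)\cdot q_\fp\bigr)=0 .
\]
\end{proposition}
\begin{proof}
It is enough to check this after applying an arbitrary $\ell\colon F_v^\times\to\cO/\fp^n$. Choose $m$ so that $\ell$ is trivial on $1+v^m$. We use (a)--(c) as if they held exactly. In general each use costs a bounded power of $t$, which amounts to multiplying $\phi$ by that power of $t(\pi)$.

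The class $\phi\bmod\fp^n$ gives an element of $H^d(\mathcal I(\cO/\fp^n))$. By (c) it corresponds to an eigenvector $f\in\cD^{F_v^\times}$ killed by $\fp^n$. By (a) there is $\tilde f\in\cD$ with $([x]-1)\tilde f=\ell(x)f$ for all units $x$. Then $f'=(\mathsf U-1)\tilde f-\ell(\varpi)f$ is fixed by $\Delta_m$. By (b) we can modify $\tilde f$ so that $f'$ is fixed by $F_v^\times$. Thus
\[
([x]-1)\tilde f=b(x):=\ell(x)f+\ord_v(x)f'\qquad(x\in F_v^\times),
\]
and $b$ is a homomorphism to $\cD^{F_v^\times}$.

Applying \eqref{eq:CH} to $\tilde f$ gives
\begin{multline*}
\bigl(\mathbf q(ss')-\varepsilon(s)\mathbf q(s')-\mathbf q(s)\bigr)\tilde f+\varepsilon(s)\mathbf q(s')b(s)\\
-\bigl(\mathbf q(s)-(\varepsilon(s)-1)\Theta(g)\bigr)b(s')=0 .
\end{multline*}
The first term is a coboundary with values in $\cD(1)$. The other two represent $b\cup\mathbf q$ and $-\mathbf q\cup b=b\cup\mathbf q$. Under the identification $H^2(F_v,\cD(1))=\cD$, this cup product is, up to sign, the value of $b$ on the Kummer class $\mathbf q$. Therefore
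\[
2g_{21}\ell(q_\fp)f+2\mathbf n f'=0,
\]
where $\mathbf n\in\mathbb T$ lifts $\ord_v(\mathbf q)$. Since $\mathbf nf=g_{21}\ord_v(q_\fp)f$, we obtain
\[
([x]-1)(2\mathbf n\tilde f)=\ell'(x)f,\qquad \ell'=2g_{21}\bigl(\ord_v(q_\fp)\,\ell-\ell(q_\fp)\ord_v\bigr).
\]

Let $\delta$ be the extension of $\cO$ by $\cO/\fp^n$ with class $\ell'$. The last equation says that $f$ extends to an element of $\Hom_{F_v^\times}(\delta,\cD)$. By (c), the class of $\phi$ lifts to $H^d(\mathcal I(\delta))$, so it is killed by the connection morphism of
\[
0\to\mathcal I(\cO/\fp^n)\to\mathcal I(\delta)\to\mathcal I(\cO)\to0 .
\]
Pull this sequence back to the constants $\cO\subset\mathcal I(\cO)$ and push it out to $\St/\fp^n$. The map $(\varphi,y)\mapsto(\varphi+y\,\ell'\circ\det,y)$ identifies the result with $\cE(2\ell')$. Hence $2\ell'(I)=0$ for every period $I$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
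In the non-solvable case $4g_{21}t(\pi)^e$ is a unit, which gives (2).

For (1), note that $A_\Pi$ has split toric reduction at $v$. It is therefore isogenous to $(\C_v^\times\otimes R)/Rq_A$ for some $q_A\in F_v^\times\otimes R$ of non-zero valuation. Modulo torsion, each $q_\fp$ is proportional to $q_A$. Proposition \ref{prop:per} shows that
\[
q_\pi/\ord_v(q_\pi)-q_A/\ord_v(q_A)\in\cO_{F_v}^\times\otimes L
\]
vanishes at every $\fp\mid p$. The logarithm identifies $\cO_{F_v}^\times\otimes L$ with $\prod_{\fp\mid p}F_v\otimes_{\Q_p}L_\fp$, so this element is zero. Thus $q_\pi\in L^\times q_A$, and the two tori are $R$-equivariantly isogenous.
\end{proof}

\section{Darmon points}\label{s:points}

For totally real $F$, Theorem \ref{thmB} removes the conjectural input from the non-archimedean case of \cite[Definition 4.2]{GMM}. The points $P_\lambda(\chi,f)$ are defined on $A_\Pi$ for every quadratic extension of $F$ and every central character. Theorem \ref{thmA} does the same at real places, under its hypotheses. By \eqref{eq:exact}, at a non-solvable odd prime $\fp$ the only factor needed to bring all periods into the lattice of $A_\Pi$ is $\ord_v(q_\fp)$.

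This falls short of the whole of Conjecture \ref{conj} for totally real fields in two respects, both at real places. At an exceptional place the field $F'$ of Section \ref{s:arch} does not exist. If $\Pi$ does not come from a Shimura curve, Proposition \ref{prop:compare} still shows that $\cT_v$ depends only on $\Pi$ and $v$ up to isogeny, but the existence of $A_\Pi$ is itself unknown in general. We prove nothing for base fields with complex places, nor about the rationality of the points predicted in \cite[Conjecture 4.3]{GMM}.

\end{document}
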